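# A switching system for quantum weak coin flipping: optimal round complexity and its sharp constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $r(\varepsilon)$ be the least number of messages in a quantum weak coin flipping protocol with bias at most $\varepsilon$. Earlier work places $r(\varepsilon)$ between $\exp(\Omega(\varepsilon^{-1/2}))$ and $(1/\varepsilon)^{O(1/\varepsilon)}$. We close this gap and identify the constant in the exponent: $\ln r(\varepsilon)\sim\pi^2/\sqrt{8\varepsilon}$ as $\varepsilon\to0$. For the upper bound, we replace the limit on the number of messages by a small switching cost in a system with interconnected obstacles, and estimate the error as this cost vanishes. The lower bound combines rational test functions with a quadrature formula.

## 1. Introduction

We study the following question from quantum cryptography.

**Problem 1.1.** Alice and Bob start from a product state, exchange quantum messages, and each output a bit. Given $\varepsilon\in(0,1/2)$, find the least number $r(\varepsilon)$ of messages in a protocol with these properties:

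- If both parties are honest, their bits agree and are uniformly distributed.
- No strategy of Alice makes an honest Bob output $0$ with probability above $1/2+\varepsilon$. No strategy of Bob makes an honest Alice output $1$ with probability above $1/2+\varepsilon$.

Such a protocol is a *weak coin flipping protocol with bias at most $\varepsilon$*; we use the formal model of [1, 10]. Classically, one party can always force its preferred outcome. Mochon [10] used Kitaev's point games to prove that $r(\varepsilon)$ is finite for every $\varepsilon>0$. His theorem also underlies optimal strong coin flipping [7].

The cost of these protocols has remained undetermined. Aharonov, Chailloux, Ganz, Kerenidis and Magnin [1] simplified Mochon's proof and obtained $r(\varepsilon)\le(1/\varepsilon)^{O(1/\varepsilon)}$. The unitaries realizing his games were constructed in [3, 4]. In the other direction, Ambainis [2] proved $r(\varepsilon)=\Omega(\log\log(1/\varepsilon))$, which Miller [9] raised to $\exp(\Omega(\varepsilon^{-1/2}))$. The bounds of [1] and [9] are the best we are aware of. They leave open even the power of $\varepsilon$ in $\ln r(\varepsilon)$.

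**Theorem 1.2.** *There is an absolute constant $C$ such that*
$$r(\varepsilon)\le C\varepsilon^{-8}\exp\Big(\frac{\pi^2}{\sqrt{8\varepsilon}}\Big),\qquad 0<\varepsilon<\tfrac12. \tag{1.1}$$
*Moreover, $\lim_{\varepsilon\to0}\sqrt\varepsilon\,\ln r(\varepsilon)=\pi^2/\sqrt8$.*

Our approach comes from the error analysis of Reisinger and Zhang [11, Sections 3.1 and 4] for systems with interconnected obstacles $v^i\ge v^j-c$. They compare such a system with a chain of ordinary obstacle problems, known as iterated optimal stopping (see also [5]). They also use the fact that its components differ by at most $c$. Each component therefore satisfies the inequalities of all regimes up to an error linear in $c$.

In our setting the regimes are the two parties, and a limit of $n$ messages produces a switching cost of order $1/n$. The difficulty lies in the constant multiplying $c$. It is exponentially large, and its exact growth determines $r(\varepsilon)$.

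The proof has three ingredients.

- We turn error estimates for a two-regime switching system into point games. The number of moves is linear in the error constant, up to a polynomial in $1/\varepsilon$. The system is dual to Kitaev's time-independent point games, and this step plays the role of the catalyst construction in [10].
- We estimate the error for vanishing switching cost. Cancellation by antisymmetric weights is an idea from Mochon's ladders [10]. The new step is to generate the weights by analytic continuation of Bohman's band-limited kernel [6].
- We prove a matching lower bound. Its plan is Miller's [9]: show that certain rational functions are concentrated, then apply complex analysis. New test functions and a quadrature argument make both steps asymptotically exact.

With a large parameter $L$, the upper bound runs as follows:
$$
\boxed{\begin{array}{c}\text{switching cost }c\\ \text{error}\lesssim L^3e^{\pi L}c+e^{-L^2/4}\end{array}}
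\xrightarrow{\ c=4/n\ }
\boxed{\begin{array}{c}\text{point game with}\\ O(L^{16}e^{\pi L})\text{ moves}\end{array}}
\longrightarrow
\boxed{\begin{array}{c}\text{protocol with bias}\\ \pi^2/(8L^2)+O(L^{-3})\end{array}}
$$

Section 2 relates point games to the switching system. Section 3 estimates the switching error and proves (1.1). Section 4 proves the lower bound.

## 2. Switching approximations of point games

We first fix notation. Unit point masses are written $[x]$ and $[x,y]$. For a finitely supported real function $q$, we put $\langle q,f\rangle=\sum qf$ and $\|q\|=\sum|q|$. For $a>0$, let
$$\varphi_a(x)=\frac a{x+a},\qquad x\in[0,\infty],\qquad \varphi_a(\infty)=0.$$
In Sections 2 and 3, $C$ denotes an absolute constant which may change from line to line.

**Definition 2.1.** A finitely supported $q:[0,\infty]\to\mathbb R$ is *valid* if $\langle q,1\rangle=0$ and $\langle q,\varphi_a\rangle\le0$ for all $a>0$. A finitely supported function $q$ on $[0,\infty]^2$ is a *horizontal move* if every row $q(\cdot,y)$ is valid. It is a *vertical move* if every column $q(x,\cdot)$ is valid.

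A *sequence of $N$ moves* consists of finitely supported probability measures $\mu_0,\dots,\mu_N$ on $[0,\infty]^2$ such that
$$\mu_0=\tfrac12[1,0]+\tfrac12[0,1]$$
and each $\mu_k-\mu_{k-1}$ is a horizontal or vertical move. It is a *point game with final value $p$* if all coordinates are finite and $\mu_N=[p,p]$.

Since $\varphi_a$ is decreasing and convex, it is valid to *raise* mass to a larger coordinate, or to *merge* masses at their barycentre.

The next result is due to Kitaev and Mochon [10]; see [1] for a complete proof. It is the only fact about quantum protocols that we need.

**Theorem 2.2.** *Let $0<\varepsilon<\varepsilon'$ and $N\ge1$.*

1. *If some protocol with $N$ messages has bias at most $\varepsilon$, then some point game with at most $CN$ moves has final value $1/2+\varepsilon'$.*
2. *If some point game with $N$ moves has final value $1/2+\varepsilon$, then some protocol with at most $CN$ messages has bias at most $\varepsilon'$.*

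Now fix $p\in(1/2,1)$ and a finite grid $G$ with
$$\{0,p,1,\infty\}\subset G\subset\{0\}\cup[p,\infty].$$
Let $\mathcal D$ be the cone of finite sums $f=c_0+\sum_{l\ge1} c_l\varphi_{a_l}$ with $c_0\in\mathbb R$ and $c_l\ge0$ for $l\ge1$. If $f\in\mathcal D$ is nonnegative on $G$, then $c_0=f(\infty)\ge0$. Checking each summand shows that
$$f(x)\text{ is nonincreasing},\qquad xf(x)\text{ is nondecreasing},\qquad f(1/t)\text{ is concave in }t\ge0. \tag{2.1}$$

Let $\mathcal D_1$ be the cone of functions on $G^2$ whose rows are restrictions of elements of $\mathcal D$. Define $\mathcal D_2$ in the same way with columns. These cones describe the supersolutions in the two regimes.

**Problem 2.3.** Given a switching cost $c\ge0$, find nonnegative $v^1\in\mathcal D_1$ and $v^2\in\mathcal D_2$ such that
$$v^1\ge v^2-c,\qquad v^2\ge v^1-c,\qquad \max(v^1,v^2)\le4\qquad\text{on }G^2\setminus\{(0,0)\}.$$

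This problem has many solutions, including constants. We define the *switching error* by
$$E(c)=\sup\Big\{v^1(p,p)-\tfrac12v^1(1,0)-\tfrac12v^2(0,1):\ (v^1,v^2)\text{ solves Problem 2.3}\Big\}.$$

Consider sequences of $N$ moves supported in $G^2$ whose odd moves are horizontal and whose even moves are vertical. Let $P_N$ be the maximum of $\mu_N(p,p)$ over these sequences. The dual of this optimization is a chain in which each function is the obstacle for the preceding one.

**Lemma 2.4.** *Let $g$ be the indicator function of $(p,p)$. Then $P_N=\inf\langle\mu_0,u_1\rangle$, where the infimum runs over all chains*
$$u_1\ge u_2\ge\dots\ge u_N\ge g \tag{2.2}$$
*with $u_k\in\mathcal D_1$ for odd $k$ and $u_k\in\mathcal D_2$ for even $k$.*

*Proof.* Let $\mu_1,\dots,\mu_N$ range over the probability measures on $G^2$, and let each $u_k$ range over its cone. With $u_{N+1}=g$, consider
$$\langle\mu_N,g\rangle-\sum_{k=1}^N\langle\mu_k-\mu_{k-1},u_k\rangle
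=\langle\mu_0,u_1\rangle+\sum_{k=1}^N\langle\mu_k,u_{k+1}-u_k\rangle .$$
Its infimum over $u$ is $\mu_N(p,p)$ if all differences are moves of the required type, and $-\infty$ otherwise. The measures range over a compact convex set, and the expression is continuous and affine in each of $\mu$ and $u$. The minimax theorem [8] gives
$$P_N=\inf_u\Big(\langle\mu_0,u_1\rangle+\sum_{k=1}^N\max_{G^2}(u_{k+1}-u_k)\Big).$$
On chains (2.2), the bracket is at most $\langle\mu_0,u_1\rangle$. Conversely, adding constants to $u_1,\dots,u_N$ leaves the bracket unchanged, and these constants can be chosen to make every maximum zero. ∎

Averaging along the chain converts its length into a switching cost.

**Proposition 2.5.** *For every $n\ge1$, we have $P_{2n+2}\ge1-E(4/n)$.*

*Proof.* The constant chain $1$ is admissible in Lemma 2.4, so it suffices to consider chains with $\langle\mu_0,u_1\rangle\le1$. Then $u_k(1,0)\le2$ and $u_k(0,1)\le2$ for all $k$. By (2.1) and (2.2),
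$$\begin{aligned}
u_3(x,y)&\le u_2(x,y)\le u_2(x,0)\le u_1(x,0)\le u_1(1,0)/p\le4&&\text{if }x\ne0,\\
u_3(x,y)&\le u_3(0,y)\le u_2(0,y)\le u_2(0,1)/p\le4&&\text{if }y\ne0.
\end{aligned}$$
Set
$$v^1=\frac1n\sum_{k=1}^nu_{2k+1},\qquad v^2=\frac1n\sum_{k=1}^nu_{2k+2}.$$
Away from the origin, $0\le v^1-v^2\le(u_3-u_{2n+2})/n\le4/n$. Hence $(v^1,v^2)$ solves Problem 2.3 with $c=4/n$. Since $v^1,v^2\le u_1$, we obtain
$$1\le v^1(p,p)\le\langle\mu_0,u_1\rangle+E(4/n),$$
and Lemma 2.4 completes the proof. ∎

It remains to remove the infinite coordinate and collect the mass which has not reached $(p,p)$. The collection step follows [10].

**Lemma 2.6.** *Let $0<\eta\le1/2$ and suppose $P_N\ge1-\eta^4$. Then there is a point game with $N+4$ moves and final value at most $p+3\eta$. Its coordinates take at most $|G|+1$ values.*

*Proof.* The increasing map $T(x)=(1+\eta)x/(1+\eta x)$ fixes $0$ and $1$, and sends $\infty$ to $X=1+1/\eta$. Moreover,
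$$\varphi_a\circ T=\frac{a\eta+(1+\eta)\varphi_{a'}}{1+\eta+a\eta},\qquad a'=\frac a{1+\eta+a\eta}.$$
Applying $T$ to both coordinates therefore maps sequences of moves to sequences of moves. We obtain a sequence in $[0,X]^2$ ending at $(1-\eta^4)[p',p']+\nu$. Here $p'=T(p)\le p+\eta$, and $\nu\ge0$ has mass $\eta^4$.

With one horizontal and one vertical move, both consisting of raises, we reach
$$(1-\eta^2)[p',p']+(\eta^2-\eta^4)[p',X]+\eta^4[X,X].$$
Put $p''=(1-\eta^2)p'+\eta^2X\le p+3\eta$. A horizontal move merges the last two masses at $(p'',X)$ and raises the first to $(p'',p')$. A vertical merge then gives $[p'',p'']$. ∎

## 3. Error estimates for vanishing switching cost

In this section we choose $p$ and $G$ so that $E(c)$ is small, while $p$ stays close to $1/2$.

### 3.1. Construction of the kernel

Both halves of Theorem 1.2 use the following estimate for the trapezoidal rule [12, Theorem 5.1].

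**Lemma 3.1.** *Let $F$ be analytic in the strip $|\operatorname{Im}z|<\beta$ and tend to zero uniformly there as $|z|\to\infty$. Suppose $\int_{\mathbb R}|F(u+\mathrm it)|\,du\le B$ for all $|t|<\beta$. Then, for $\omega>0$ and $u_0\in\mathbb R$,*
$$\Big|\omega\sum_{k\in\mathbb Z}F(u_0+k\omega)-\int_{\mathbb R}F(u)\,du\Big|\le\frac{2B}{e^{2\pi\beta/\omega}-1}.$$

Bohman's kernel [6] is the even entire function
$$b(z)=\frac{4\pi\cos^2(z/2)}{(\pi^2-z^2)^2}.$$
It is nonnegative on $\mathbb R$ and satisfies $|b(z)|\le Ce^{|\operatorname{Im}z|}(1+|z|)^{-4}$. We have $b(\pm\pi)=1/(4\pi)$, and $b$ vanishes at all other odd multiples of $\pi$. Applying Lemma 3.1 with $\omega=2\pi$ and $u_0=\pi$, and letting $\beta\to\infty$, gives
$$\int_{\mathbb R} b(u)\,du=1,\qquad\int_{\mathbb R} u^2b(u)\,du=\pi^2. \tag{3.1}$$

For the rest of this section, $L$ is a sufficiently large integer, and
$$\omega=L^{-2},\qquad\delta=e^{-L^2/2},\qquad I=\{j\in\mathbb Z:|j|\le L^4\}.$$
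Define
$$\rho(z)=L\,b(Lz)e^{-z^2},\qquad K(z)=\frac{\rho(z+\mathrm i\pi)-\rho(z-\mathrm i\pi)}{2\pi\mathrm i},\qquad\sigma(z)=\frac1{1+e^{-z}}.$$
Let $K_k=\omega K(k\omega)$ for $|k|\le L^3$, and $K_k=0$ otherwise. Finally, set
$$R(u)=\sum_kK_k\,\sigma(u-k\omega),\qquad Z=\omega\sum_{j\in I}\rho(j\omega).$$

**Lemma 3.2.** *The numbers $K_k$ are real, $K_{-k}=-K_k$, and*
$$\sum_k|K_k|\le CLe^{\pi L},\qquad\sup_{u\in\mathbb R}|R(u)-\rho(u)|\le\delta, \tag{3.2}$$
$$Z\ge1-10L^{-2},\qquad\omega\sum_{j\in I}(j\omega)^2\rho(j\omega)\le\pi^2L^{-2}+\delta. \tag{3.3}$$

*Proof.* The function $\rho$ is even and real on $\mathbb R$, so $K$ is odd and real on $\mathbb R$. The bound
$$|\rho(u+\mathrm it)|\le CLe^{L|t|-u^2},\qquad|t|\le\pi+1, \tag{3.4}$$
gives the first inequality in (3.2).

Fix $u\in\mathbb R$. The function $\rho(z)/(1-e^{z-u})$ has exactly one possible pole in $|\operatorname{Im}z|\le\pi$, at $z=u$, with residue $-\rho(u)$. At $z=w\pm\mathrm i\pi$ it equals $\rho(z)\sigma(u-w)$. Integrating clockwise around the strip yields
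$$\int_{\mathbb R}K(w)\sigma(u-w)\,dw=\rho(u).$$
For $|\operatorname{Im}z|<1$ we have $|\sigma(u-z)|\le1$. By Lemma 3.1 with $\beta=1$, replacing this integral by its trapezoidal sum costs at most $CLe^{(\pi+1)L-2\pi L^2}$. Discarding the terms with $|k\omega|>L$ costs at most $CLe^{\pi L-L^2}$. Both bounds are uniform in $u$, which proves (3.2).

Since $1-u^2\le e^{-u^2}\le1$, (3.1) implies
$$\int_{\mathbb R}\rho(u)\,du\ge1-\pi^2L^{-2},\qquad \int_{\mathbb R} u^2\rho(u)\,du\le\pi^2L^{-2}.$$
By (3.4) and Lemma 3.1, the sums in (3.3) differ from these integrals by at most $\delta$. ∎

### 3.2. The switching error and the number of messages

We now take
$$p=\frac12+\frac{\pi^2}{8L^2}+\frac1{L^3},\qquad x_j=p(1+e^{j\omega}),\qquad\theta_j=\frac p{x_j}=\sigma(-j\omega),$$
$$G=\{0,p,1,\infty\}\cup\{x_j:|j|\le L^4+L^3\}. \tag{3.5}$$
On this grid, the kernel yields two inequalities within a single regime.

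**Lemma 3.3.** *The weights $w_j=2\omega\theta_j\rho(j\omega)/Z$, $j\in I$, are nonnegative and sum to one. Every nonnegative $f\in\mathcal D$ satisfies*
$$\sum_kK_{k-j}\,\theta_k\big(f(0)-f(x_k)\big)\ge-\delta f(0),\qquad j\in I, \tag{3.6}$$
$$\sum_{j\in I}w_jf(x_j)\le f(1). \tag{3.7}$$

*Proof.* For $a>0$, let $s=\ln(1+a/p)>0$. Then
$$\theta_k\big(\varphi_a(0)-\varphi_a(x_k)\big)=\frac p{x_k+a}=e^{-s}\sigma(s-k\omega).$$
For $f=\varphi_a$, the left side of (3.6) is therefore $e^{-s}R(s-j\omega)$. This is at least $-\delta$, by (3.2) and $\rho\ge0$. The general case follows by linearity, because $\sum_{l\ge1}c_l\le f(0)$.

The weights sum to one because $\theta_j+\theta_{-j}=1$ and $\rho$ is even. Since $|\sigma'|\le1/4$ on $\mathbb R$,
$$\theta_j^2+\theta_{-j}^2=\tfrac12+2(\theta_j-\tfrac12)^2\le\tfrac12+\tfrac18(j\omega)^2.$$
Hence (3.3) gives
$$\sum_{j\in I}w_j\theta_j\le\frac12+\frac{\pi^2L^{-2}+\delta}{8(1-10L^{-2})}\le p.$$
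Equivalently, $\sum_jw_j/x_j\le1$. By (2.1), the function $t\mapsto f(1/t)$ is concave and nondecreasing, so Jensen's inequality proves (3.7). ∎

We apply (3.6) to the rows of $v^1$ and the columns of $v^2$. Because the weights are antisymmetric, the interior terms will involve only $v^1-v^2$, which the obstacles bound by $c$.

**Theorem 3.4.** *For the grid (3.5) and every $c\ge0$,*
$$E(c)\le CL^3e^{\pi L}\,c+e^{-L^2/4}.$$

*Proof.* Let $(v^1,v^2)$ solve Problem 2.3, and put $\bar v^i=v^i-v^1(p,p)$. Then $|\bar v^i|\le4$ away from the origin.

Apply (3.6) to $v^1(\cdot,x_j)$ and $v^2(x_j,\cdot)$, multiply by $\omega\theta_j$, and sum over $j\in I$. Using $\sum_kK_{k-j}\theta_k=R(-j\omega)$ and $\omega|I|\le3L^2$, we find
$$\omega\sum_{j\in I}\theta_jR(-j\omega)\big(\bar v^1(0,x_j)+\bar v^2(x_j,0)\big)\ge S-24L^2\delta, \tag{3.8}$$
where
$$S=\omega\sum_{j\in I}\sum_kK_{k-j}\theta_k\theta_j\big(\bar v^1(x_k,x_j)+\bar v^2(x_j,x_k)\big).$$
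Write $S=S_0+S_++S_-$ according to whether $k\in I$, $k>L^4$ or $k<-L^4$. Set
$$\Lambda=\omega|I|\sum_k|K_k|\le CL^3e^{\pi L}.$$

In $S_0$, exchange $j$ and $k$ in the terms containing $\bar v^2$. Since $K_{j-k}=-K_{k-j}$, this gives
$$|S_0|=\Big|\omega\sum_{j,k\in I}K_{k-j}\theta_k\theta_j\,(v^1-v^2)(x_k,x_j)\Big|\le\Lambda c.$$
In $S_+$ we have $\theta_k\le e^{-L^2}$, so $|S_+|\le8\Lambda e^{-L^2}$.

Every nonzero term of $S_-$ has $j\omega,k\omega\le L-L^2$. For either such index $l$, and any nonnegative $f\in\mathcal D$ with $f(p)\le4$, (2.1) gives
$$0\le f(p)-f(x_l)\le4(1-\theta_l)\le4e^{L-L^2}.$$
Compare successively the values $v^1(x_k,x_j)$, $v^1(p,x_j)$, $v^2(p,x_j)$, $v^2(p,p)$ and $v^1(p,p)$. This yields
$$|\bar v^1(x_k,x_j)|\le8e^{L-L^2}+2c.$$
The same bound holds with $j$ and $k$ exchanged, so $|\bar v^2(x_j,x_k)|\le8e^{L-L^2}+3c$. Altogether,
$$|S|\le6\Lambda c+24\Lambda e^{L-L^2}. \tag{3.9}$$

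Next, replace $R(-j\omega)$ by $\rho(j\omega)$ on the left side of (3.8). By (3.2), this changes it by at most $24L^2\delta$. Using the obstacle constraints and then (3.7), the resulting expression satisfies
$$\begin{aligned}
\frac Z2\sum_{j\in I}w_j\big(\bar v^1(0,x_j)+\bar v^2(x_j,0)\big)
&\le\frac Z2\sum_{j\in I}w_j\big(\bar v^2(0,x_j)+\bar v^1(x_j,0)+2c\big)\\
&\le Z\Big(\tfrac12v^2(0,1)+\tfrac12v^1(1,0)-v^1(p,p)+c\Big).
\end{aligned}$$
As $Z\ge1/2$, we conclude that
$$v^1(p,p)-\tfrac12v^1(1,0)-\tfrac12v^2(0,1)\le c+2|S|+96L^2\delta.$$
The theorem now follows from (3.9). ∎

Combining this estimate with Section 2 gives the upper bound.

**Theorem 3.5.** *For every sufficiently large integer $L$, there is a point game with at most $3L^{16}e^{\pi L}$ moves and final value at most*
$$\frac12+\frac{\pi^2}{8L^2}+\frac4{L^3}.$$
*Its coordinates take $O(L^4)$ values. In particular, (1.1) holds.*

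*Proof.* Take $n=\lceil L^{16}e^{\pi L}\rceil$. Theorem 3.4 gives $E(4/n)\le L^{-12}$, so $P_{2n+2}\ge1-L^{-12}$ by Proposition 2.5. Lemma 2.6 with $\eta=L^{-3}$ yields the point game.

For small $\varepsilon$, choose $L=\lceil\pi/\sqrt{8\varepsilon}\rceil+3$. Then
$$\varepsilon\ge\frac{\pi^2}{8(L-3)^2}\ge\frac{\pi^2}{8L^2}\Big(1+\frac6L\Big)>\frac{\pi^2}{8L^2}+\frac4{L^3}.$$
Theorem 2.2 gives $r(\varepsilon)\le CL^{16}e^{\pi L}$, which proves (1.1) for small $\varepsilon$. The remaining values of $\varepsilon$ follow because $r$ is nonincreasing. ∎

**Remark 3.6.** The following formal comparison explains the improvement and is not used in the proofs. The condition on $p$ in Lemma 3.3 is essentially $p\ge2\,\mathbb E[\sigma(U)^2]$, where $U$ has density proportional to $\rho$. If $\rho$ is replaced by $(\sigma')^k$, then $\sigma(U)$ has the $\mathrm{Beta}(k,k)$ law. The condition becomes $p\ge(k+1)/(2k+1)$, and these are the final values approached by Mochon's family [10]. That family needs $k$ of order $1/\varepsilon$. Bohman's kernel achieves the same variance with bandwidth $L$ of order $1/\sqrt\varepsilon$.

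## 4. Optimality of the exponent

Throughout this section we consider a point game with $N$ moves and final value $p=1/2+\varepsilon$, where $\varepsilon>0$.

Letting $a\to0$ in Definition 2.1 shows that every valid $q$ has $q(0)\le0$. No move can therefore create mass at the origin, and $\mu_k(0,0)=0$ for all $k$.

Let $H$ be the sum of all horizontal moves and of the transposes of all vertical moves. Then $H$ is a horizontal move with $H(0,0)=0$ and $\|H\|\le2N$. Every symmetric function $f$ on $[0,\infty)^2\setminus\{(0,0)\}$ satisfies
$$\langle H,f\rangle=f(p,p)-f(1,0). \tag{4.1}$$
As in [9], we study the profiles of the rows of $H$:
$$m_y(a)=-\sum_x\frac{H(x,y)}{x+a}\ge0,\qquad a>0.$$
Only finitely many profiles are nonzero. The profile $m_0$ extends continuously to $a=0$. Also,
$$\sum_xxH(x,y)=\lim_{a\to\infty}a^2m_y(a)\ge0. \tag{4.2}$$

The first lemma shows that $m_y$ concentrates near $a=y-1$.

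**Lemma 4.1.** *For $\eta>0$, set*
$$a_\eta(y)=\frac y{1+\eta y},\qquad\nu_\eta(y)=\frac{m_y(a_\eta(y))}{1+\eta y},\qquad z_\eta(y)=y-1-a_\eta(y).$$
*Then, for all $a,\eta>0$,*
$$\sum_ym_y(a)\le\frac2a,\qquad\sum_y\nu_\eta(y)\ge\frac\eta{4+\eta},\qquad\sum_yz_\eta(y)^2\nu_\eta(y)\le2\varepsilon. \tag{4.3}$$

*Proof.* Each row of $H$ sums to zero, so functions of $y$ alone do not contribute to $\langle H,\cdot\rangle$. Applying (4.1) to $(x+a)^{-1}+(y+a)^{-1}$ gives
$$\sum_ym_y(a)=\frac1a+\frac1{1+a}-\frac2{p+a}\le\frac2a.$$
Next, apply (4.1) to
$$\psi(x,y)=\frac1{x+y+\eta xy}=\frac1{(1+\eta y)(x+a_\eta(y))}.$$
Since $p\ge1/2$, this yields
$$\sum_y\nu_\eta(y)=1-\frac1{2p+\eta p^2}\ge\frac\eta{4+\eta}.$$

Finally, take $f=x+y-(x+y-1)^2\psi$, for which $f(p,p)-f(1,0)\le2\varepsilon$. Expanding $x+y-1=(x+a_\eta(y))+z_\eta(y)$ shows that
$$f(x,y)=\frac{\eta y}{1+\eta y}\,x-z_\eta(y)^2\psi(x,y)+(\text{a function of }y).$$
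The last inequality in (4.3) now follows from (4.1) and (4.2). ∎

We next pass to logarithmic coordinates. Fix $Y\ge1$, and define
$$\mathcal Y=[Y+1,Y+2],\qquad J=\Big\{\frac1{y(y-1)}:y\in\mathcal Y\Big\},\qquad L=\frac{\pi Y}{(2Y+4)\sqrt{2\varepsilon}}.$$
Write $|J|$ for the length of the interval $J$. For $y\in\mathcal Y$, put
$$M_y(s)=y^{-1}e^{-\sqrt L\,s^2}\,m_y\big((y-1)e^s\big).$$
Below, limits are taken along an arbitrary sequence of point games with $\varepsilon\to0$. Constants may depend on $Y$.

**Lemma 4.2.** *We have*
$$\sum_{y\in\mathcal Y}\int_{\mathbb R}M_y(s)\,ds\ge\frac{|J|}{(2Y+3)^2}-o(1),\qquad
\sum_{y\in\mathcal Y}\int_{\mathbb R}s^2M_y(s)\,ds\le\frac{2\varepsilon|J|}{Y^2}+o(\varepsilon).$$

*Proof.* For fixed $y\in\mathcal Y$, the relation $a_\eta(y)=(y-1)e^s$ is a bijection between $\eta>0$ and $s<\ln(y/(y-1))$. Under this change of variables,
$$\eta=\frac{e^{-s}}{y-1}-\frac1y,\qquad z_\eta(y)=(y-1)(1-e^s),\qquad M_y(s)\,|ds|=e^{-\sqrt L\,s^2}\nu_\eta(y)\,|d\eta|. \tag{4.4}$$

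Fix $\eta$ in the interior of $J$. The function $z_\eta(y)=\eta y^2/(1+\eta y)-1$ is strictly increasing, and its zero $y_*$ lies in the interior of $\mathcal Y$. For small $\varepsilon$, every row with $|z_\eta(y)|\le\varepsilon^{1/3}$ therefore lies in $\mathcal Y$ and has $|s|\le2\varepsilon^{1/3}$. On these rows, $e^{-\sqrt Ls^2}\to1$ uniformly.

By (4.3), the total $\nu_\eta$-mass of these rows is at least
$$\frac\eta{4+\eta}-2\varepsilon^{1/3}=\frac1{(2y_*-1)^2}-2\varepsilon^{1/3}\ge\frac1{(2Y+3)^2}-2\varepsilon^{1/3}.$$
Integrating over $\eta\in J$ and using Fatou's lemma proves the first assertion.

For the second, split the integrals at $|s|=L^{-1/8}$. If $|s|\le L^{-1/8}$, then (4.4) shows that $\eta$ lies within $o(1)$ of $J$ and that
$$s^2\le(1+o(1))Y^{-2}z_\eta(y)^2,$$
uniformly in $y\in\mathcal Y$. By (4.3), this part contributes at most $2\varepsilon|J|Y^{-2}+o(\varepsilon)$.

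If $|s|>L^{-1/8}$ and $L\ge16$, put $t=s+\ln(y-1)$. Then
$$s^2e^{-\sqrt Ls^2}\le e^{-L^{1/4}/2}e^{-s^2}\le Ce^{-L^{1/4}/2}e^{-t^2/2}.$$
By the first inequality in (4.3), this part contributes at most
$$Ce^{-L^{1/4}/2}\int_{\mathbb R}e^{-t^2/2-t}\,dt=o(\varepsilon).\qquad∎$$

The functions $M_y$ are analytic in a strip of half-width $\pi$. Such strong concentration on the real line forces them to be large in that strip.

**Theorem 4.3.** *We have $\liminf_{\varepsilon\to0}\sqrt\varepsilon\,\ln r(\varepsilon)\ge\pi^2/\sqrt8$.*

*Proof.* Let $F_y(s)=(s^2-\pi^2/L^2)M_y(s)$. Since $\pi^2/L^2=2\varepsilon(2Y+4)^2/Y^2$, Lemma 4.2 gives
$$\sum_{y\in\mathcal Y}\int_{\mathbb R}F_y(s)\,ds\le\frac{2\varepsilon|J|}{Y^2}\Big(1-\frac{(2Y+4)^2}{(2Y+3)^2}\Big)+o(\varepsilon)\le-\kappa\varepsilon \tag{4.5}$$
for small $\varepsilon$, where $\kappa>0$ depends only on $Y$.

Fix $\beta\in(0,\pi)$. For $x\ge0$ and $|\arg a|\le\beta$, we have $|x+a|\ge|a|\cos(\beta/2)$. Hence $F_y$ is analytic in $|\operatorname{Im}s|<\beta$, and for $L\ge1$,
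$$|F_y(u+\mathrm it)|\le C_\beta\|H(\cdot,y)\|\,e^{\pi^2\sqrt L}(1+u^2)e^{-u^2-u},\qquad|t|<\beta.$$
Apply Lemma 3.1 with $\omega=2\pi/L$ and $u_0=\pi/L$. The nodes are the odd multiples of $\pi/L$, and $F_y$ is nonnegative at every one of them. Since $\|H\|\le2N$, it follows that
$$\sum_{y\in\mathcal Y}\int_{\mathbb R}F_y(s)\,ds\ge-C_\beta N\,e^{\pi^2\sqrt L-\beta L}.$$
Comparing with (4.5), we obtain $\ln N\ge\beta L-o(L)$. Thus
$$\liminf\sqrt\varepsilon\,\ln N\ge\frac{\beta\pi Y}{\sqrt2\,(2Y+4)}.$$
The right side tends to $\pi^2/\sqrt8$ as $\beta\to\pi$ and $Y\to\infty$.

Finally, Theorem 2.2 converts a protocol with $r(\varepsilon)$ messages into a point game with at most $Cr(\varepsilon)$ moves and final value $1/2+\varepsilon+\varepsilon^2$. The same lower limit therefore holds for $r(\varepsilon)$. ∎

Theorems 3.5 and 4.3 together prove Theorem 1.2.

## 5. Conclusions

Quantum weak coin flipping with bias $\varepsilon$ requires, and can be achieved with, $\exp\big((1+o(1))\pi^2/\sqrt{8\varepsilon}\big)$ messages. The upper bound follows from a first-order estimate in the switching cost for a system with interconnected obstacles. One factor $\pi$ in the constant is the half-width of the strip in which the profiles are analytic. The other comes from the least possible variance of a nonnegative band-limited kernel.

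We have not determined the next term in the expansion of $\ln r(\varepsilon)$. In particular, we do not know whether (1.1) is optimal up to a polynomial factor. It would also be interesting to find the sharp exponent when the two parties are allowed different biases, and the round complexity of near-optimal strong coin flipping [7].
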